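\documentclass[12pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,bm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\hX}{\widehat X}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\SL}{SL}

\begin{document}
\title[The error term in Khintchine--Groshev on affine subspaces]{The error term in the inhomogeneous Khintchine--Groshev theorem on affine subspaces and analytic manifolds}
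\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the solutions of inhomogeneous dual Diophantine inequalities on an affine subspace of $\R^n$ of exponent less than $n$, and on every analytic manifold spanning such a subspace. We prove an asymptotic formula, a central limit theorem and a law of the iterated logarithm, with a variance that does not depend on the subspace. The homogeneous problem behaves differently: we prove the limit laws on a large class of subspaces, and show that the law of the iterated logarithm fails on certain extremal lines.
\end{abstract}
\maketitle

\section{Introduction}

Fix $n\ge2$. An \emph{approximating function} is a non-increasing function $\psi:[1,\infty)\to(0,\infty)$. For $a=(a_0,\ba)\in\R\times\R^n$ and $y\in\R^n$ write $P_a(y)=a_0+\ba\cdot y$. Given a real function $\theta$, let $N^\theta(y,Q)$ be the number of $a\in\Z^{n+1}$ with
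\begin{equation}\label{ineq}
|P_a(y)+\theta(y)|<\psi(\|\ba\|^n),\qquad 1\le\|\ba\|\le Q,
\end{equation}
where $\|\cdot\|$ is the supremum norm. The volume of the region \eqref{ineq} is
\[
\Psi(Q)=2^{n+1}\int_1^{Q^n}\psi(k)\,dk .
\]
The Khintchine--Groshev theorem says that, for almost every $y$, the count $N^0(y,Q)$ is bounded exactly when $\Psi$ is. Schmidt \cite{Schmidt} sharpened results of this kind to asymptotic formulae with error $O(\Psi^{1/2+\ep})$.

The true size of the error is described by limit laws. Let $\cM$ be a submanifold of $\R^n$, with its induced Lebesgue measure, and suppose that $\Psi(Q)\to\infty$. We say that $N^\theta$ is \emph{Gaussian on $\cM$ with variance $\sigma^2\Psi$} if both of the following hold.
\begin{enumerate}
\item[(CLT)] If $y$ is distributed according to any absolutely continuous probability measure on $\cM$, then $(N^\theta(y,Q)-\Psi(Q))/\sqrt{\Psi(Q)}$ converges in law to the centred normal distribution of variance $\sigma^2$.
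\item[(LIL)] For almost every $y\in\cM$ and either choice of sign,
\[
\limsup_{Q\to\infty}\ \pm\,\frac{N^\theta(y,Q)-\Psi(Q)}{\sqrt{2\Psi(Q)\log\log\Psi(Q)}}=\sigma .
\]
\end{enumerate}

On the real line such laws come from continued fractions; see \cite{Philipp}. In higher dimensions the central limit theorem at Dirichlet's exponent is due to Dolgopyat, Fayad and Vinogradov \cite{DFV} and, with weights, to Bj\"orklund and Gorodnik \cite{BG}. Inhomogeneous versions appear in \cite{DFV,AG,Li}, and Aggarwal, Das and Ghosh \cite{ADG} treat two or more forms with a fixed non-Liouville shift. In all these works the point ranges over the whole ambient space.

For nondegenerate manifolds the Khintchine--Groshev dichotomy was proved in \cite{BKM,Ber,BBKM}, following \cite{KM}, and its inhomogeneous form in \cite{BaBeVe}. Affine subspaces need a Diophantine condition \cite{K03,K08}. Under such a condition Beresnevich, Ganguly, Ghosh and Velani \cite{BGGV} proved both halves of the inhomogeneous dichotomy. Their paper is our starting point. It decides whether \eqref{ineq} has infinitely many solutions; we find how many there are, and the exact size and distribution of the error.

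The proofs of the limit laws in $\R^n$ rest on effective equidistribution in the space of lattices. On an affine subspace even qualitative equidistribution can fail, however well the subspace behaves in the Khintchine--Groshev theorem. The obstruction comes from number fields and was identified by Shah and Yang \cite{SY24,SY}. We show that it has no effect on the inhomogeneous limit laws, whereas it can destroy the homogeneous ones.

\subsection{Diophantine conditions}
From now on $\cM$ is a connected analytic submanifold of $\R^n$ of dimension $d\ge1$, and $\theta$ is analytic on $\cM$. Fix a compact set $B\subset\cM$ with non-empty interior in $\cM$, and write $\|\cdot\|_B$ for the supremum over $B$. For an integer $q\ge0$ consider the following condition.
\begin{enumerate}
\item[$(D_q)$] There are $v_q<n$ and $c_q>0$ such that $\|P_a+q\theta\|_B\ge c_q(1+\|\ba\|)^{-v_q}$ for all $a\in\Z^{n+1}$ with $(a,q)\ne0$.
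\end{enumerate}
In one case we need a uniform version.
\begin{enumerate}
\item[$(D_\infty)$] Condition $(D_q)$ holds for all $q\ge1$, with $v_q$ independent of $q$ and with $c_q\gg q^{-K}$ for some $K$.
\end{enumerate}
The functions $P_a+q\theta$ lie in a finite dimensional space of analytic functions, so the choice of $B$ is irrelevant.

These conditions are easy to read off. Parametrise the affine hull of $\cM$ as $x\mapsto(x,(1,x)A)$. For a column $\bm\theta$ let $\omega(A;\bm\theta)$ be the supremum of those $v$ for which $\|A\ba'+\ba''+\bm\theta\|<\|\ba'\|^{-v}$ has infinitely many integer solutions, and put $\omega(A)=\omega(A;\bm0)$.
\begin{itemize}
\item $(D_0)$ means that $\omega(A)<n$. It is automatic if $\cM$ lies in no hyperplane.
\item If $\theta$ is not the restriction of an affine function, then $\|P_a+q\theta\|_B\gg q$, so $(D_\infty)$ is automatic.
\item If $\theta=(1,x)\bm\theta$ and $q\ge1$, then $(D_q)$ means that $\omega(A;q\bm\theta)<n$ and that no $P_a+q\theta$ with $a\in\Z^{n+1}$ vanishes identically.
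\end{itemize}

\subsection{The main theorems}
We begin with the asymptotic formula.

\begin{theorem}\label{T1}
Suppose that $(D_0)$ holds, and that either $\theta=0$ or $(D_1)$ holds. Let $\psi$ be an approximating function with $k\psi(k)$ bounded. Then, for almost every $y\in\cM$ and every $\ep>0$,
\[
N^\theta(y,Q)=\Psi(Q)+O_{y,\ep}\big(1+\Psi(Q)^{1/2+\ep}\big).
\]
\end{theorem}

The next statement is the principal result of the paper.

\begin{theorem}\label{T2}
Suppose that $(D_q)$ holds for every $q\ge0$. If $d=1$ and $n$ is odd, suppose also that $(D_\infty)$ holds. Let $k\psi(k)$ be non-increasing and $\sum\psi(k)=\infty$. Then $N^\theta$ is Gaussian on $\cM$ with variance $\Psi$.
\end{theorem}

Thus, when $\theta$ is not affine, the only hypothesis on the manifold is $\omega(A)<n$.

For the homogeneous problem we need a notion from \cite{SY}. Call a $d$-dimensional affine subspace $\sH$ \emph{arithmetic} if $n+1=er$ with $e\ge2$ and $r\ge d+1$, and there is a number field $\mathbb F\subset\R$ of degree $e$ with the following property. For every $K$, the projective closure of $\sH$ lies within distance $H(\mathscr T)^{-K}$ of an $(r-1)$-dimensional projective subspace $\mathscr T$ defined over $\mathbb F$. Here $H$ is the Weil height.

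\begin{theorem}\label{T3}
Let $\sH$ be a proper affine subspace of dimension $d\ge1$ which is not arithmetic and has $\omega(A)<n$. Suppose that $d\ge2$ or that $n$ is even. Let $\psi(k)=c_0/k$ with $c_0>0$. Then $N^0$ is Gaussian on $\sH$ with variance
\[
\Big(\frac{4\zeta(n)}{\zeta(n+1)}-2\Big)\Psi .
\]
\end{theorem}

The condition $\omega(A)<n$ alone does not suffice in general.

\begin{theorem}\label{T4}
Let $1,\omega_2,\dots,\omega_e$ be an integral basis of a number field $\mathbb F\subset\R$ of degree $e\ge2$, and put $n=2e-1$. The line
\[
\sH=\{(x,\omega_2x,\dots,\omega_ex,\omega_2,\dots,\omega_e):x\in\R\}
\]
has $\omega(A)\le e-1<n$. Nevertheless, for $\psi(k)=c_0/k$ and almost every $y\in\sH$,
\[
\limsup_{Q\to\infty}\frac{|N^0(y,Q)-\Psi(Q)|}{\sqrt{\Psi(Q)\log\Psi(Q)}}>0 .
\]
\end{theorem}

\noindent{\em Remarks}\/:
\begin{enumerate}
\item If $\omega(A)>n$ and $\psi(k)=1/k$, the multiples of good approximations to $A$ make $N^0(y,Q)$ exceed a positive power of $Q$ for arbitrarily large $Q$, at every $y\in\cM$. So $(D_0)$ is best possible apart from the case $\omega(A)=n$, which we do not treat.

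\item Theorem \ref{T1}, applied to $\min\{\psi(k),1/k\}$, gives the Khintchine--Groshev dichotomy for every approximating function. For shifts satisfying $(D_1)$ this recovers the Lebesgue measure results of \cite{BGGV}. It also extends them to analytic submanifolds of affine subspaces, as anticipated there. The higher exponents $\omega_j(A)$ used in \cite{BGGV} are not needed; for extremality this is known from \cite{Huang,SY24}.

\item If $\cM$ lies in no hyperplane, Theorem \ref{T2} applies to every irrational constant $\theta$, except that Liouville numbers are excluded for curves with $n$ odd. For the Veronese curve and $\theta=x^{n+1}$ it counts the monic integer polynomials that are small at a typical real number.

\item If $d\ge n/2$, or if $n+1$ is prime, the hypotheses of Theorem \ref{T3} on $\sH$ reduce to $\omega(A)<n$. This includes all hyperplanes.

\item On the line of Theorem \ref{T4}, (LIL) fails for $\theta=0$ whatever the value of $\sigma$, but holds for $\theta=x^2$ by Theorem \ref{T2}.
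\end{enumerate}

\medskip
The proof separates three tasks. Conditional \emph{means} must be known with a power saving, and we get this from nondivergence and an elementary lattice point count (\S\S\ref{sec:slow}--\ref{sec:mean}). \emph{Moments} of order greater than two must be bounded after truncation (\S\ref{sec:mom}). Here the direct argument stops at exactly two, and Theorem \ref{T4} shows that this is a real barrier. The \emph{variance} is needed only qualitatively. We do not identify the limiting distribution of the lattices, but only show that the shift is uniformly distributed modulo the lattice (\S\ref{sec:cov}). Gordin's martingale approximation \cite{Gordin} then combines the three.

\section{The block decomposition}\label{sec:blocks}

Put $m=n+1$ and index the coordinates of $\R^m$ by $0,\dots,n$. Let $\BB(\rho)$ be the closed ball of radius $\rho$ about the origin. For $D\subset\R^m$ let $D^{+\delta}=D+\BB(\delta)$ and $D^{-\delta}=\{v:v+\BB(\delta)\subset D\}$. The letter $c$ stands for positive constants which may change from line to line.

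After a permutation of coordinates, $\cM$ is locally the image of an analytic map $f(x)=(x,f_{d+1}(x),\dots,f_n(x))$. We write $P_a(x)$ and $\theta(x)$ for the values at $f(x)$. It suffices to work with normalised Lebesgue measure on an arbitrary sufficiently small cube $B\subset\R^d$ whose side is a power of $2^{-m}$. For (CLT) this is because every probability density is an $L^1$ limit of convex combinations of the densities of such measures.

Define elements of $\SL_m(\R)$ by
\begin{align*}
g_t&=\diag(2^{nt},2^{-t},\dots,2^{-t}),& u_\tau v&=v+(\tau_1v_1+\dots+\tau_dv_d)e_0\quad(\tau\in\R^d),\\
h_0(x)a&=(P_a(x),\ba),& h(x)a&=(P_a(x),\nabla P_a(x),a_{d+1},\dots,a_n).
\end{align*}
For real $s$ we abbreviate $u_{(s,0,\dots,0)}$ to $u_s$. The matrix $z(x)=h(x)h_0(x)^{-1}$ commutes with $g_t$. For an integer $q\ge0$ let $\cG_t^q(x)$ be the set of vectors
\[
v_a(x)=g_th(x)\big(a+q\theta(x)e_0\big),\qquad a\in\Z^m,\quad(a,q)\ne0 .
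\]
Let $\cG_t^*(x)$ be the set of non-zero vectors in the dual of the lattice $g_th(x)\Z^m$. By Taylor's formula, if $\|\tau\|\le2^{\sqrt t}$ and $q\le2^{\sqrt t}$, then
\begin{equation}\label{taylor}
v_a(x+2^{-mt}\tau)=\Phi\big(u_\tau v_a(x)\big),
\end{equation}
where $\Phi$ is an affine map, independent of $a$, within $O(2^{-t/2})$ of the identity. Indeed, its linear part is $I+O((1+\|\tau\|^2)2^{-mt})$ and its translation part is $O(q\|\tau\|2^{-t})$. Local linearisations of this kind are used in \cite{Shah09,BY,SW}.

Let $k\psi(k)$ be bounded. For integers $t\ge t_0$, with $t_0$ large, put
\[
H_t=\sup\{H\ge1:\psi(H^n)\ge2^{-mt}H\},\qquad r_t=2^{-t}H_t .
\]
Then $H_t\to\infty$, $H_t\le H_{t+1}\le2^mH_t$ and $r_t\ll1$. Let $X_t(x)$ count the solutions of the first inequality in \eqref{ineq} with $H_t<\|\ba\|\le H_{t+1}$. Take $q=0$ in the homogeneous case and $q=1$ otherwise. Then
\[
X_t(x)=\#\big(\cG_t^q(x)\cap z(x)\Omega_t\big),
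\]
where
\[
\Omega_t=g_t\{(v_0,v'):H_t<\|v'\|\le H_{t+1},\ |v_0|<\psi(\|v'\|^n)\}\subset\BB(2^mr_t).
\]
We put $\mu_t=\vol\Omega_t=\Psi(H_{t+1})-\Psi(H_t)$.

For each $H\geq1$ we have $\sum_{t:H_t>H}2^{-mt}H\le2\psi(H^n)$. Integrating against $H^{n-1}dH$ gives $\sum_{t\le N}r_t^m\ll1+\Psi(H_N)$. Hence we may choose numbers $\eta_t$ with
\begin{equation}\label{eta}
\eta_t\ge(2^mr_t)^m,\qquad t^{-2}\ll\eta_t\ll1,\qquad V_N:=\sum_{t\le N}\eta_t\ll1+\Psi(H_N).
\end{equation}
If $k\psi(k)$ is non-increasing, then $H_{t+1}\le2H_t$, so $r_t$ is non-increasing. In that case we take $\eta_t=2^{m^2}\max_{s\le t}(s/t)^2r_s^m$. This satisfies \eqref{eta}, because $\eta_t\ll t^{-2}\sum_{s\le t}sr_s^m$. Moreover $\eta_t$ is non-increasing and $t^2\eta_t$ is non-decreasing, so
\begin{equation}\label{eta2}
\eta_s\asymp\eta_t\ \text{ for } s\asymp t,\qquad t\eta_t\ll V_t .
\end{equation}

Call a Borel set $\Omega\subset\BB(\rho)$ \emph{tame at scale $\rho$} if $\vol\big((\partial\Omega)^{+\delta}\big)\ll\rho^n\delta$ for $0<\delta\le\rho$. In the variables $(|v_0|,\|v'\|)$, the set $\Omega_t$ is bounded by two segments and a monotone curve. So it is tame at scale $\eta_t^{1/m}$, uniformly in $t$.

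\section{Estimating the measure of points with slow vectors}\label{sec:slow}

A function $F$ is $(C,\alpha)$-good on an open set if, on every ball inside it, the proportion of points with $|F|<\ep\sup|F|$ is at most $C\ep^\alpha$. The members of a finite dimensional space of analytic functions are locally $(C,\alpha)$-good with uniform constants \cite[Corollary 3.3]{K03}, and so are norms of vectors of such functions. We take $B$ so small that this applies, on a fixed large dilate of $B$, to the span of $\theta$ and of all minors of $h$ and $h^{-1}$.

Write $|\Delta|$ for the covolume of a discrete group $\Delta$ in its span. The nondivergence theorem of Kleinbock and Margulis \cite[Theorem 5.2]{KM} then gives the following. Let $p(x)=gh(x)$ or $p(x)=g\,{}^{\mathrm t}h(x)^{-1}$, with $g\in\SL_m(\R)$. If $\sup_B|p(x)\Delta|\ge1$ for every non-zero subgroup $\Delta\subset\Z^m$, then
\begin{equation}\label{KM}
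\big|\{x\in B:p(x)\Z^m\cap\BB(\ep)\ne\{0\}\}\big|\ll\ep^\alpha,
\end{equation}
uniformly in $g$. The next lemma verifies the hypothesis; compare \cite{SY24}.

\begin{lemma}\label{growth}
Assume $(D_0)$. There is $\kappa>0$ such that $\sup_B|g_th(x)\Delta|\gg2^{\kappa t}$ for all $t\ge0$ and all subgroups $\Delta\subset\Z^m$ of rank $k\in[1,n]$.
\end{lemma}

\begin{proof}
We may take $v=v_0\in[n-1,n)$. Let $\delta$ be the supremum of $\|P_a\|_B/\|a\|$ over the span of $\Delta$. By Minkowski's theorem $\Delta$ has a non-zero vector of norm $O(|\Delta|^{1/k})$, so $\delta\gg|\Delta|^{-(v+1)/k}$.

Let $\bw$ be the exterior product of a basis of $\Delta$. The part of $h_0(x)\bw$ involving $e_0$ has norm comparable to that of the contraction of $\bw$ by the form $a\mapsto P_a(x)$. Its supremum over $B$ is therefore $\asymp\delta|\Delta|$, and $g_t$ multiplies it by $2^{(m-k)t}$. No vector in $\bigwedge^k\R^m$ is contracted by more than $2^{-kt}$. Writing $|\Delta|=2^{kt}E$, we obtain
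\[
\sup_B|g_th(x)\Delta|\gg\max\big\{E,\ E^{1-(v+1)/k}\,2^{(n-v)t}\big\}.
\]
The exponent of $E$ in the second term lies in $[-n,0]$. So we may take $\kappa=(n-v)/m$.
\end{proof}

Given $\gamma>0$, call a vector $v$ \emph{$\ep$-slow} if $\|v\|\le\ep^{-\gamma}$ and $|v_1|\le\ep$. For vectors of a dual lattice we use $v_0$ in place of $v_1$. In both cases this coordinate is the speed at which $u_s$ moves the vector.

\begin{proposition}\label{slow}
Assume $(D_0)$. There is $\gamma\in(0,1/(2n))$ with the following property. Let $q=*$, or let $q\ge0$ satisfy $(D_q)$. If $t$ is large in terms of $q$ and $2^{-\sqrt t}\le\ep\le1$, then
\[
\big|\{x\in B:\tfrac12\cG_t^q(x)\text{ contains an $\ep$-slow vector}\}\big|\ll\ep^\gamma .
\]
The implied constant is independent of $q$. Under $(D_\infty)$ the estimate holds for all large $t$ and all $1\le q\le2^{\sqrt t}$.
\end{proposition}

\begin{proof}
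The assertion becomes weaker as $\gamma$ decreases, and we may assume that $\ep$ is small.

For $q=0$ let $b=\ep^{1/m}\diag(1,\ep^{-1},1,\dots,1)$. It maps $\ep$-slow vectors into $\BB(\ep^{1/m-\gamma})$, and multiplies each covolume by at least $\ep$. So Lemma \ref{growth} allows us to apply \eqref{KM} to $bg_th(x)$, and the claim follows. The case $q=*$ is the same, since primitive subgroups of a unimodular lattice and of its dual have the same covolumes. Let $\gamma_0$ be an exponent that works in these two cases.

For $q\ge1$ we use the transference argument of \cite{BV}. Put $\gamma=\gamma_0/5$ and
\[
F_a(x)=\max\{\ep^\gamma\|v_a(x)\|,\ \ep^{-1}|v_a(x)_1|\}.
\]
These functions are uniformly good, and we must bound the measure of $\bigcup_a\{F_a\le2\}$. By $(D_q)$,
\[
\sup_B\|v_a\|\gg\max\{2^{-t}\|\ba\|,\ c_q2^{nt}(1+\|\ba\|)^{-v_q}\}.
\]
This grows exponentially in $t$, uniformly in $a$; under $(D_\infty)$ it does so uniformly in $q\le2^{\sqrt t}$ as well. Hence $\sup_BF_a>\ep^{-\gamma}$ for large $t$.

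Consider the pairs $(a,J)$ in which $J$ is a maximal dyadic subcube of $B$ with $\sup_JF_a\le\ep^{-\gamma}$. For each $a$ these cubes cover $\{F_a\le2\}$. Goodness on the parent of $J$ gives $|J\cap\{F_a\le2\}|\ll\ep^{\alpha\gamma}|J|$. Let $\cE$ be the exceptional set for $q=0$ with parameters $\sqrt\ep$ and $\gamma_0$. If $(a,J)$ and $(a',J')$ are distinct pairs and $J\subset J'$, then $a\ne a'$, and the vector $v_a-v_{a'}$ shows that $J\subset\cE$. So the pairs with $J\not\subset\cE$ have disjoint cubes. The measure in question is therefore $O(\ep^{\gamma_0/2}+\ep^{\alpha\gamma})$. It remains to decrease $\gamma$.
\end{proof}

We fix this $\gamma$ for the rest of the paper.

\section{A mean value formula on unipotent orbits}\label{sec:mean}

We use freely Minkowski's theorems on the successive minima $\lambda_1\le\dots\le\lambda_m$, and Mahler's relation between the minima of a lattice and those of its dual; see \cite{Cassels}.

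\begin{lemma}\label{siegel}
Let $L$ be large and $\ep=L^{-\gamma/5}$. Let $\Lambda$ be a unimodular lattice such that, for some $s\in[0,L]$, the dual of $u_s\Lambda$ has no non-zero $L^{-1/2}$-slow vector. Let $\xi\in\R^m$, let $R\ge1$, and let $D\subset\BB(R)$ be a Borel set. Then
\[
\frac1L\int_0^L\#\{v\in u_s(\Lambda+\xi)\cap D:|v_1|\ge\ep\}\,ds
\]
lies between $\vol D^{-\ep}-O(R^m\ep)$ and $\vol D^{+\ep}+O(R^m\ep)$. The same is true with the roles of the lattice and its dual exchanged.
\end{lemma}

\begin{proof}
By duality, $u_s\Lambda$ has a fundamental domain on which $|w_0|\ll L^{1/2}$ and $|w_i|\ll L^{-\gamma/2}$ for $i\ge1$. Applying $u_{-s}$, we find a fundamental domain $\Pi$ of $\Lambda$ on which $|w_0|\le\ep^2L$ and $|w_i|\le\ep^2$ for $i\ge1$.

Let $|v_1|\ge\ep$ and $w\in\Pi$, and put $s'=(sv_1-w_0)/(v_1+w_1)$. For $0\le s\le L$ we have
\[
\|u_{s'}(v+w)-u_sv\|\le\ep^2,\qquad|s'-s|\le4\ep L,\qquad ds'/ds=1+O(\ep).
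\]
Therefore
\[
\int_0^L\one_D(u_sv)\,ds\le(1+O(\ep))\int_{-4\ep L}^{L+4\ep L}\one_{D^{+\ep}}(u_{s'}(v+w))\,ds' .
\]
Integrate over $w\in\Pi$ and sum over $v$. The sets $v+\Pi$ are disjoint and $u_{s'}$ preserves volume, so the upper bound follows. For the lower bound use $D^{-\ep}$ and the interval $[4\ep L,L-4\ep L]$, and note that the sets $v+\Pi$ with $|v_1|\ge\ep$ cover $\{y:|y_1|\ge2\ep\}$.

On dual vectors $u_s$ acts by $v\mapsto v-sv_0e_1$. This is the same action in other coordinates, which gives the last assertion.
\end{proof}

To each large $t$ we attach the parameters
\begin{gather*}
j_t=\lfloor(\log t)^2\rfloor,\qquad T=T_t=2^{(\log t)^3},\qquad M=M_t=2^{(\log t)^4},\\
L=2^{m\ell},\qquad\text{where $\ell$ is an integer with }(\log t)^5\le\ell\le5(\log t)^5 .
\end{gather*}
Each of $t,\,2^{j_t},\,T,\,M,\,L$ eventually exceeds any fixed power of the one before.

By an \emph{orbit} we mean a unimodular lattice $\Lambda$ and a vector $\xi$, moved by $u_\tau$ with $\tau$ uniformly distributed in $[0,L)^d$. Put $\Lambda_\tau=u_\tau\Lambda$, and $\cG_\tau^q=u_\tau(\Lambda+q\xi)$ for $q\ge1$. Let $\cG^0_\tau$ and $\cG_\tau^*$ be the sets of non-zero vectors of $\Lambda_\tau$ and of its dual. The orbit is \emph{$q$-regular} (at level $M$) if
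\begin{equation}\label{reg}
\PP(\cG_\tau^q\cap D\ne\emptyset)\le2\vol D^{+1/M}\qquad\text{for all Borel sets }D\subset\BB(M).
\end{equation}
Since $g_{-j}u_\tau g_j=u_{2^{-mj}\tau}$, the image of an orbit under $g_{-j}$, $j\geq0$, is an orbit with $2^{-mj}L$ in place of $L$. It inherits $q$-regularity at level $2^{-nj}M$.

Divide $B$ into cubes of side $2^{-ms}$, called \emph{atoms of level $s$}. Let $J$ be an atom of level $t-\ell$, with lower corner $x_J$. We parametrise it by $x=x_J+2^{-mt}\tau$ and attach to it the orbit given by $\Lambda=g_th(x_J)\Z^m$ and $\xi=2^{nt}\theta(x_J)e_0$.

\begin{proposition}\label{regular}
Assume $(D_0)$, and let $q=*$ or let $q\ge0$ satisfy $(D_q)$. For large $t$, the proportion of atoms of level $t-\ell$ whose orbit is not $q$-regular is at most $M^{-2}$. Under $(D_\infty)$ this holds uniformly for $1\le q\le M$.
\end{proposition}

\begin{proof}
Put $\ep=L^{-\gamma/5}$. On each atom let $\cS$ be the event that one of $\cG_\tau^*,\cG_\tau^0,\cG_\tau^q$ contains an $L^{-1/2}$-slow or an $\ep$-slow vector. By \eqref{taylor} and Proposition \ref{slow}, the average of $\PP(\cS)$ over the atoms is $O(\ep^\gamma)$. So $\PP(\cS)\le\ep^{\gamma/2}$, except on a proportion $O(\ep^{\gamma/2})\le M^{-2}$ of the atoms.

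Fix $\tau_2,\dots,\tau_d$. Either all $\tau_1\in[0,L)$ give points of $\cS$, or Lemma \ref{siegel} applies to this segment. Outside $\cS$, each point of $\cG^q_\tau\cap\BB(M)$ has speed at least $\ep$. Hence
\[
\PP(\cG_\tau^q\cap D\ne\emptyset)\le\PP(\cS)+\vol D^{+\ep}+O(M^m\ep).
\]
For non-empty $D$ we have $\vol D^{+1/M}\ge M^{-m}$, so \eqref{reg} follows.
\end{proof}

\section{Moment estimates}\label{sec:mom}

In this section $q\in\{0,1\}$ is fixed and $\cG_\tau=\cG_\tau^q$. We assume that $t$ is large and that the orbit is regular for $*$, $0$ and $q$. A number is \emph{moderate} if it lies between $T^{-C}$ and $T^C$, for a constant $C$ independent of $t$. By \eqref{reg}, a box centred at the origin with moderate sides is met by $\cG_\tau$, $\cG_\tau^0$ or $\cG_\tau^*$ with probability $O(\text{its volume})$. Throughout, $\rho\ll1$ is moderate and $\lambda_i=\lambda_i(\Lambda_\tau)$.

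\begin{lemma}\label{tail}
For moderate $S\ge1$ we have $\PP\big(\#(\cG_\tau\cap\BB(\rho))\ge S\big)\ll\rho^mS^{-2}$. The same holds for $g_{-j}\cG_\tau$ if $j\geq0$ and $2^j$ is moderate.
\end{lemma}

\begin{proof}
For bounded $S$ this follows from regularity, so let $S$ be large. The count is at most $\#(\Lambda_\tau\cap\BB(2\rho))\ll\prod_i\max\{1,\rho/\lambda_i\}$. As $\lambda_1\cdots\lambda_m\asymp1$, there is $k\in[1,n]$ with
\begin{equation}\label{prod}
\lambda_1\cdots\lambda_k\ll\rho^k/S .
\end{equation}
Then $\lambda_1\ll(\rho^k/S)^{1/k}$, and the dual lattice has a non-zero vector of norm $\ll1/\lambda_m\ll(\rho^k/S)^{1/(m-k)}$. So \eqref{prod} has probability
\begin{equation}\label{prod2}
\ll\rho^mS^{-m/\min\{k,m-k\}} .
\end{equation}
The argument uses regularity only at level $\sqrt M$, so it applies to $g_{-j}\cG_\tau$.
\end{proof}

For $j\in\Z$, divide $[0,L)^d$ into \emph{$j$-cubes} of side $2^{mj}$. The segments of length $2^{mj}$ in the direction $\tau_1$ that make up these cubes are the \emph{$j$-segments}. Let $\E^{[j]}$ and $\E^{(j)}$ denote averaging over $j$-cubes and over $j$-segments respectively.

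\begin{lemma}\label{window}
Let $j\ge0$ and $\rho\le2^{-j}$, and let $\delta\le1$ be moderate. The event $\cG_\tau\cap\BB(\rho)\ne\emptyset$ is a union $\cS\cup\cA$ with
\[
\PP(\cS)\ll\delta\rho^m,\qquad\E\big(\E^{(j)}\one_\cA\big)^{3/2}\ll\delta^{-3/2}2^{-mj/2}\rho^m .
\]
In particular, if $\cE$ is a union of $j$-segments and $\PP(\cE)\ll\delta^6$, then
\begin{equation}\label{gain}
\PP(\cE\cap\{\lambda_1\le2^{-j}\})\ll\delta\,2^{-mj}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\cS$ and $\cA$ be the events that $\cG_\tau\cap\BB(\rho)$ has a point with $|v_1|\le\delta\rho$ and with $|v_1|>\delta\rho$ respectively. The bound for $\cS$ follows from regularity. Put
\[
Z(\tau)=\#\big(g_{-j}\cG_\tau\cap\BB((d+1)2^j\rho)\big).
\]
Every point that visits $\BB(\rho)$ somewhere on the $j$-cube of $\tau$ is counted by $Z(\tau)$. Lemma \ref{tail} gives
\begin{equation}\label{Z}
\E\min\{1,\beta Z\}^p\ll\beta^p2^{mj}\rho^m\qquad(1\le p<2,\ \beta\text{ moderate}).
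\end{equation}
A point with $|v_1|>\delta\rho$ stays in $\BB(\rho)$ for a $\tau_1$-interval of length at most $2/\delta$. So $\E^{(j)}\one_\cA\le\min\{1,2\delta^{-1}2^{-mj}Z\}$, and \eqref{Z} gives the second bound.

Finally take $q=0$ and $\rho=2^{-j}$. By H\"older's inequality,
\[
\PP(\cE\cap\cA)\le\PP(\cE)^{1/3}\|\E^{(j)}\one_\cA\|_{3/2}\ll\delta\,2^{-mj}.\qedhere
\]
\end{proof}

To pass beyond the exponent $2$ we impose the following condition.
\begin{enumerate}
\item[(T)] Either $m$ is odd; or $d\ge2$; or $q=1$ and the orbit is $q'$-regular for all $1\le q'\le M$.
\end{enumerate}

\begin{lemma}\label{tail2}
Under {\rm(T)} there is $p_0=p_0(n)>2$ such that, for moderate $S\ge1$,
\[
\PP\big(\#(\cG_\tau\cap\BB(\rho))\ge S\big)\ll\rho^mS^{-p_0}.
\]
\end{lemma}

\begin{proof}
By \eqref{prod2} we need only treat \eqref{prod} with $m=2k$ and $S$ large. We claim that, for moderate $r=2^{-j}\le1$,
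\begin{equation}\label{claim}
\PP\big(\lambda_k\le r,\ \cG_\tau\cap\BB(\rho)\ne\emptyset\big)\ll r^{m+c}.
\end{equation}
This suffices. Indeed, put $r_0=\rho S^{-1/k}$ and fix a small $\ep>0$. Under \eqref{prod}, either $\lambda_1\le r_0^{1+\ep}$ or $\lambda_k\ll r_0^{1-k\ep}$. Regularity and \eqref{claim} bound the two contributions by $O(r_0^{m+c'})\ll\rho^mS^{-2-c'/k}$, with $c'>0$.

To prove the claim put $\eta=r^m=r^{2k}$. When $\lambda_k\le r$, let $\bw$ be the exterior product of $k$ independent vectors of $\Lambda_\tau\cap\BB(r)$. Thus $\|\bw\|\ll r^k$.

\smallskip
\emph{The case $d\ge2$.} First consider the event that there are $w,w'\in\Lambda_\tau\cap\BB(r)$ with
\begin{equation}\label{minor}
|w_1w_2'-w_2w_1'|\ge\eta^{3/4}r^2 .
\end{equation}
A given pair of this kind lies in $\BB(r)$ for a set of $(\tau_1,\tau_2)$ of area at most $4\eta^{-3/4}$. This is a proportion $O(\eta^{5/4})$ of a $j$-cube. Form $Z$ as above, for $\cG^0_\tau$ and the radius $r$. By \eqref{Z} the event has probability
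\[
\ll\E\min\{1,\eta^{5/4}Z^2\}\le\E\min\{1,\eta^{5/8}Z\}^{9/5}\ll\eta^{9/8}.
\]

If no pair satisfies \eqref{minor}, the coordinates of $\bw$ involving both $e_1$ and $e_2$ are $O(\eta^{3/4}r^k)$. Let $b=r^2\diag(1,\eta^{-1},\eta^{-1},1,\dots,1)\in\SL_m(\R)$. Then
\[
\|b\bw\|\ll r^{3k}\eta^{-5/4}=\eta^{1/4}.
\]
Since $bu_sb^{-1}=u_{\eta s}$, this bound persists along the whole $j$-segment of $\tau$. On that segment $b\Lambda_\tau$ has a non-zero vector of norm $O(\eta^{1/(4k)})$. By regularity, the union of all such segments has probability $O(\eta^{1/2})$. Now \eqref{gain} gives \eqref{claim}.

\smallskip
\emph{The case $d=1$.} Here $q=1$. Consider the unimodular lattice
\[
\widehat\Lambda_\tau=\{(v,q'):q'\in\Z,\ v\in u_\tau(\Lambda+q'\xi)\}\subset\R^{m+1}.
\]
Put $b=r\diag(1,\eta^{-1},1,\dots,1)\in\SL_m(\R)$ and $\widehat b=\diag(r^{-1/(2m)}b,\,r^{1/2})\in\SL_{m+1}(\R)$. The norm of $b$ on $\bigwedge^i\R^m$ is $r^{i-m}$. So, for $v\in\cG_\tau\cap\BB(\rho)$, we have $\|b\bw\|\ll1$ and $\|b(\bw\wedge v)\|\ll r$. Hence the non-zero vector $\bw\wedge(v,1)$ satisfies
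\[
\big\|\widehat b\,(\bw\wedge(v,1))\big\|\ll r^{1-(k+1)/(2m)}+r^{1/2-k/(2m)}\ll r^{1/4}.
\]
Again this persists along the $j$-segment. There $\widehat b\,\widehat\Lambda_\tau$ has a non-zero vector of norm $O(r_1)$, where $r_1=r^{1/(4k+4)}$. Up to sign, such a vector comes from a point of $\cG_\tau^{q'}$, with $0\le q'\ll r^{-1/2}$, lying in a fixed box of volume $O(r^{1/2}r_1^m)$. Summing over $q'$ and using (T), we see that these segments have total probability $O(r_1^m)$. Once more \eqref{gain} gives \eqref{claim}.
\end{proof}

When (T) is not assumed we put $p_0=2$.

\begin{proposition}\label{moments}
Let $\Omega$ be tame at scale $\rho$. Put $\eta=\rho^m$, $\mu=\vol\Omega$, $X=\#(\cG_\tau\cap\Omega)$ and $\hX=\min\{X,T\}$. For $1<p<p_0$ and $0\le j\le j_t$,
\[
\E\hX^p\ll\eta,\qquad\E\big|\E^{[j]}\hX-\mu\big|^p\ll\eta2^{-cj},\qquad\E\big|\hX-\E^{[-j]}\hX\big|^p\ll\eta2^{-cj}.
\]
\end{proposition}

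\begin{proof}
The first bound follows from Lemmas \ref{tail} and \ref{tail2}, and holds for $p=1$ too.

If $X$ is not constant on a $(-j)$-cube, then throughout that cube $\cG_\tau$ has a point within $O(2^{-mj}\rho)$ of $\partial\Omega$. By \eqref{reg} such cubes have total probability $O(\eta2^{-mj})$. H\"older's inequality and the first bound, with a larger $p$, give the third.

For the second bound, interpolation with the first reduces us to $p=3/2$. By Jensen's inequality we may replace $\E^{[j]}$ by $\E^{(i)}$ for any $i\le j$. We may also assume that $j$ is large. We first show that
\begin{equation}\label{unweighted}
\E\big|\E^{(j)}\hX-\mu\big|^{3/2}\ll2^{-c_1j}\qquad\text{for some }c_1\in(0,1).
\end{equation}
Put $L'=2^{mj}$ and $\ep=(L')^{-\gamma/5}$. Call a $j$-segment \emph{fine} if at one of its points neither $\cG^0_\tau$ nor $\cG_\tau^*$ has an $(L')^{-1/2}$-slow vector. By regularity the other segments have probability $O((L')^{-1/4})$. On a fine segment $\lambda_1\gg(L')^{-3/2}$, so $X\ll(L')^{2m}$ and hence $X=\hX$.

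Let $X'$ count the points of $\cG_\tau\cap\Omega$ with $|v_1|\ge\ep$. Lemma \ref{siegel} gives $\E^{(j)}X'=\mu+O(\ep)$ on fine segments, and regularity gives $\PP(X\ne X')\ll\ep$. Thus
\[
|\E^{(j)}\hX-\mu|\le O(\ep)+\E^{(j)}\big((\hX+\mu)\one_\cE\big)
\]
for an event $\cE$ of probability $O(\ep)$. As $\E\hX^{7/4}\ll1$, this proves \eqref{unweighted}.

If $\eta\ge2^{-c_1j/2}$ we are done. Otherwise put $i=\lfloor c_1j/(2m)\rfloor$, so that $\rho\le2^{-i}$. Apply Lemma \ref{window} with $i$ in place of $j$ and $\delta=2^{-i/4}$. Then
\[
\hX\le\hX\one_\cS+\hX\one_{\{\hX>1/\delta\}}+\delta^{-1}\one_\cA .
\]
Since $\E\hX^{7/4}\ll\eta$, the first two terms have moments of order $3/2$ that are $O(\eta\delta^{1/7})$. After $\E^{(i)}$ is applied, the corresponding moment of the last term is $O(\delta^{-3}2^{-mi/2}\eta)\ll2^{-3i/4}\eta$. Finally $\mu^{3/2}\ll\eta^{3/2}\ll\eta2^{-cj}$.
\end{proof}

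\section{Computation of the covariance}\label{sec:cov}

In this section $q=1$. We consider a sequence of orbits, with $t\to\infty$, such that
\begin{equation}\label{seq}
\text{for each $q'\in\{*,0,1,2,\dots\}$, all but finitely many of them are $q'$-regular.}
\end{equation}
Let $\mathcal Y=(\SL_m(\R)\ltimes\R^m)/(\SL_m(\Z)\ltimes\Z^m)$ be the space of translates $\Lambda+\xi$ of unimodular lattices.

\begin{lemma}\label{ratner}
The laws of $\cG^1_\tau$ form a tight sequence of measures on $\mathcal Y$. Every limit $\nu$ is invariant under all translations of $\R^m$, and $\nu$-almost surely $\Lambda$ has no non-zero vector with $v_1=0$. This remains true for any lengths $L$ and levels $M$ tending to infinity.
\end{lemma}

\begin{proof}
Tightness follows from \eqref{reg} and Mahler's criterion. As $L\to\infty$, the measure $\nu$ is invariant under $U=\{u_s:s\in\R\}$. The bound \eqref{reg} passes to the limit for open boxes. So the following hold for $\nu$-almost every point $g\Z^m+\xi$:
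\begin{enumerate}
\item[(a)] no vector $v=ga+q'\xi$ with $(a,q')\in\Z^{m+1}\setminus\{0\}$ has $v_1=0$;
\item[(b)] no non-zero vector of the dual of $g\Z^m$ has $v_0=0$.
\end{enumerate}

Fix such a point, and write $\tilde g$ for the map $a\mapsto ga+\xi$. Let $\mathbf L$ be the smallest algebraic $\Q$-subgroup of the affine group containing $\tilde g^{-1}U\tilde g$. By Ratner's theorem \cite{Ratner} and \cite[Proposition 3.2]{Shah91}, the $U$-trajectory of the point equidistributes with respect to a probability measure invariant under $\tilde g\,\mathbf L(\R)^0\tilde g^{-1}$. Since $\nu$ is the average of these measures, it suffices to show that $\mathbf L$ contains all translations.

The linear part of $\mathbf L$ is irreducible on $\Q^m$. Indeed, let $W\ne0$ be an invariant rational subspace. Then $gW$ is $U$-invariant, and by (a) it contains a vector with $v_1\ne0$. Hence $e_0\in gW$. By (b) no non-zero vector of the dual lattice annihilates $gW$, so $W$ is the whole space.

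The translations in $\mathbf L$ form an invariant rational subspace. If it is zero, then $\mathbf L$ is isomorphic to its linear part, which is reductive because it is irreducible. Complete reducibility of the action on $\Q^{m+1}$ then gives a fixed point $a/q'\in\Q^m$. So $U$ fixes $ga+q'\xi$, contrary to (a).
\end{proof}

\begin{proposition}\label{cov}
Assume \eqref{seq} and {\rm(T)}. For each orbit let $\Omega,\Omega'$ be tame at scale $\rho$, with uniform constants, where $t^{-2}\ll\rho^m\ll1$. Let $\hX,\hX'$ be the corresponding truncated counts. Then
\[
\E(\hX\hX')=\vol(\Omega\cap\Omega')+\vol\Omega\,\vol\Omega'+o(\rho^m).
\]
\end{proposition}

\begin{proof}
Proposition \ref{moments} with $j=j_t$ shows that the truncated count in a tame set has mean equal to the volume of the set, up to $o(\rho^m)$. This holds for $\cG^0_\tau$ as well as for $\cG_\tau^1$. On passing to subsequences we have two cases.

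\smallskip
\emph{The case $\rho\gg1$.} Suppose that the laws converge to $\nu$. By the remark just made and uniform integrability, the $\nu$-mean of $\#(\Lambda\cap D\setminus\{0\})$ is $\vol D$ for boxes $D$, and hence for all Borel sets. Given $\Lambda$, the vector $\xi$ is uniformly distributed modulo $\Lambda$, by Lemma \ref{ratner}. The usual unfolding (compare \cite{Rogers,RSW}) therefore gives
\begin{align*}
\int\#(\cG\cap D)\,\#(\cG\cap D')\,d\nu(\cG)&=\int\sum_{w\in\Lambda}\vol\big(D\cap(D'-w)\big)\,d\nu\\
&=\vol(D\cap D')+\vol D\,\vol D' .
\end{align*}
If $D,D'$ are finite unions of cubes, the integrand on the left is continuous $\nu$-almost everywhere. The truncated products are uniformly integrable since $p_0>2$. This proves the proposition for fixed sets of this form. By tameness, $\Omega$ and $\Omega'$ can be approximated from inside and outside, with arbitrarily small error in volume, by members of a fixed finite family of such sets.

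\smallskip
\emph{The case $\rho\to0$.} Let $\cE_0$ be the event that $\cG_\tau\cap\BB(\rho)$ has at least two points. Outside $\cE_0$ the product $\hX\hX'$ equals the count in $\Omega\cap\Omega'$. By H\"older's inequality it suffices to show that $\PP(\cE_0)=o(\rho^m)$.

Choose $j$ with $2\rho\le2^{-j}<4\rho$; then $\lambda_1\le2^{-j}$ on $\cE_0$. Let $\cE$ be the union of the $j$-segments that meet $\cE_0$. Let $C_\ep\subset\mathcal Y$ be the closed set of translates containing two distinct points $v,v'\in\BB(2)$ with $|v_0v_1'-v_1v_0'|\le\ep$. This determinant is $U$-invariant. So $g_{-j}\cG_\tau\in C_{2^{1-mj}}$ for all $\tau\in\cE$.

Lemma \ref{ratner} applies to the orbits $g_{-j}\cG_\tau$. Any limit gives measure zero to $C_0$: for a fixed lattice vector $w=v'-v$ with $w_1\ne0$, the determinant is a non-zero linear form in $v$. Since $C_\ep$ decreases to $C_0$, we get $\PP(\cE)\to0$. Now \eqref{gain} gives $\PP(\cE_0)\ll\delta\rho^m$ eventually, for each fixed $\delta>0$.
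\end{proof}

\section{The asymptotic formula: proof of Theorem \ref{T1}}\label{sec:T1}

We return to the cube $B$. Let $\E_s$ denote averaging over the atoms of level $s$, and put $\pi_s=\E_s-\E_{s-1}$. Define
\[
\hX_t=\min\{X_t,T_t\},\qquad Y_t=(\E_{t+j_t}-\E_{t-j_t})\hX_t .
\]
Call an atom $J$ of level $t-\ell$ \emph{good for $t$} if its orbit satisfies the assumptions of \S\ref{sec:mom}. In the proofs of Theorems \ref{T2} and \ref{T3} we include (T) among these. By Proposition \ref{regular}, the atoms that are not good have total measure $O(1/M_t)$.

On a good atom, compare $X_t$ with the count of $\cG_\tau$ in $\Omega=z(x_J)\Omega_t$. By \eqref{taylor} they agree unless $\cG_\tau$ has a point within $O(2^{-t/2})$ of $\partial\Omega$. This has probability $O(1/M_t)$. The truncated counts are at most $T_t$, so such events do not affect the bounds of Proposition \ref{moments}. Also, $j$-cubes correspond to atoms of level $t-j$. We conclude that, for $1<p<p_0$ and all $s$,
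\begin{equation}\label{key}
\|\hX_t\|_p^p\ll\eta_t,\qquad\|\hX_t-\mu_t-Y_t\|_p^p\ll\eta_t2^{-cj_t},\qquad\|\pi_sY_t\|_p^p\ll\eta_t2^{-c|s-t|},
\end{equation}
and
\begin{equation}\label{key2}
\|\E_{t-j}\hX_t-\mu_t\|_p^p\ll\eta_t2^{-cj}\qquad(0\le j\le j_t).
\end{equation}
These estimates hold for the normalised measure on each good atom. They also hold on $B$, since the remaining atoms contribute only $O(T_t^p/M_t)$. By the first bound in \eqref{key} and the Borel--Cantelli lemma, almost surely $X_t=\hX_t$ for large $t$. The second bound then gives
\begin{equation}\label{close}
\sum_t|X_t-\mu_t-Y_t|<\infty\qquad\text{almost surely.}
\end{equation}

\begin{lemma}\label{series}
Let $1<p\le2$. Suppose that each $Z_t$ is a finite sum $\sum_i\pi_{t+i}Z_t$, and that $\|\pi_{t+i}Z_t\|_p^p\le(1+|i|)^{-4}w_t$ with $\sum w_t<\infty$. Then $\sum Z_t$ converges almost surely.
\end{lemma}

\begin{proof}
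For fixed $i$ the variables $\pi_{t+i}Z_t$ are martingale differences. Apply the inequalities of Doob and of von Bahr and Esseen \cite{BE}, and sum over $i$. This gives
\[
\Big\|\sup_{N'\ge N}\Big|\sum_{N\le t\le N'}Z_t\Big|\Big\|_p\ll\Big(\sum_{t\ge N}w_t\Big)^{1/p}\longrightarrow0 .\qedhere
\]
\end{proof}

Take $p<2$ close to $2$, and apply the lemma to $Z_t=V_t^{-1/p-\ep}Y_t$. This is permitted by \eqref{key}, since $\sum\eta_tV_t^{-1-p\ep}<\infty$. Partial summation, \eqref{close} and \eqref{eta} give, almost surely,
\[
N^\theta(f(x),H_{N+1})-\Psi(H_{N+1})=\sum_{t\le N}Y_t+O(1)\ll1+\Psi(H_N)^{1/p+\ep}.
\]
As $N^\theta$ is monotonic in $Q$ and $\mu_t\ll1$, Theorem \ref{T1} follows. \hfill$\Box$

\section{The limit laws: proof of Theorem \ref{T2}}\label{sec:T2}

Now $p_0>2$, \eqref{eta2} holds, and $V_N\asymp\Psi(H_N)\to\infty$. Fix $r\in(1,2)$ with $2r<p_0$. Put
\[
D_s=\sum_t\pi_sY_t,\qquad R_N=\sum_{t\le N}Y_t-\sum_{s\le N}D_s=\sum_{t\le N<s}\pi_sY_t-\sum_{s\le N<t}\pi_sY_t .
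\]
Only terms with $|s-t|\le j_t$ occur, and the $D_s$ are martingale differences. By \eqref{key} and \eqref{eta2},
\begin{equation}\label{DR}
\|D_s\|_p^p+\|R_s\|_p^p\ll\eta_s\qquad(1<p<p_0).
\end{equation}
Since $\sum\eta_sV_s^{-r}<\infty$, both $R_s$ and $X_s$ are almost surely $o(\sqrt{V_s})$. Hence, for $H_N\le Q\le H_{N+1}$,
\begin{equation}\label{mart}
N^\theta(f(x),Q)-\Psi(Q)=\sum_{s\le N}D_s+o(\sqrt{V_N})\qquad\text{almost surely.}
\end{equation}
The main point is to prove that, with $\sigma=1$,
\begin{equation}\label{QV}
\sum_{s\le N}D_s^2\sim\sigma^2\Psi(H_N)\qquad\text{almost surely.}
\end{equation}
Choose a large integer $s_0$. Put $s_{i+1}=s_i+\lceil2(\log s_i)^5\rceil$ and $I_i=(s_i,s_{i+1}]$, and write $s^-=s_{i-1}$ for $s\in I_i$.

\subsection{Passing to conditional expectations}\label{step1}
We show that
\begin{equation}\label{S1}
\sum_{s\le N}\big(D_s^2-\E_{s^-}D_s^2\big)=o(V_N)\qquad\text{almost surely.}
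\end{equation}
Let $1\le j\le\log_2(1/\eta_s)$, so that $j\ll\log s$. For $|t-s|\le j/2$ use $\E_{s-j}|\pi_sY_t|\le2\E_{s-j}\hX_t$ and \eqref{key2}. For the other $t$ use \eqref{key}. This gives
\[
\big\|\E_{s-j}|D_s|\big\|_r\ll j\big(\eta_s^{1/r}2^{-cj}+\eta_s\big)\ll\eta_s^{1/r}2^{-c_2j}
\]
for some $c_2>0$. Put $S=2^{c_2j/2}$ and write $D_s^2\le S|D_s|+D_s^2\one_{\{|D_s|>S\}}$. By \eqref{DR} with some $p>2r$, we obtain $\|\E_{s-j}D_s^2\|_r^r\ll\eta_s2^{-cj}$. The left side is non-increasing in $j$, and is always $O(\eta_s)$. So for all $j\ge0$,
\[
\|\pi_{s-j}D_s^2\|_r^r\ll\eta_s(2^{-cj}+\eta_s^c),
\]
where we may take $c<r-1$.

If $j<s-s^-$, then $j\ll(\log s)^5$, and \eqref{eta2} gives $\eta_s^c\ll(V_s/s)^c\ll V_s^c(1+j)^{-4}$. So Lemma \ref{series} applies to $(D_s^2-\E_{s^-}D_s^2)/V_s$, with $w_s\ll\eta_sV_s^{c-r}$. Kronecker's lemma now yields \eqref{S1}.

\subsection{Evaluating the conditional expectations}\label{step2}
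By Proposition \ref{regular} and the Borel--Cantelli lemma, almost every $x$ has the following property. For all but finitely many pairs $(t,\ell)$, the atom of level $t-\ell$ containing $x$ is good for $t$; and these atoms satisfy \eqref{seq}. Fix such an $x$. Let $J$ be its atom of level $s_{i-1}$, with $i$ large, and let $\E_J$ be the average over $J$.

If $t$ is within $2j_t$ of $I_i$, then $\ell=t-s_{i-1}$ lies in the permitted range. So \eqref{key} holds on $J$ for these $t$. In particular $\E_JR_{s_i}^2+\E_JR_{s_{i+1}}^2\ll\eta_{s_i}$. For $t,t'\in I_i$, orthogonality gives
\[
|\E_J(Y_tY_{t'})|\le\sum_s|\E_J(\pi_sY_t\,\pi_sY_{t'})|\ll\eta_t2^{-c|t-t'|}.
\]
Now $\sum_{I_i}D_s=\sum_{I_i}Y_t-R_{s_{i+1}}+R_{s_i}$. Take second moments on $J$. For every fixed $k_0$ we get
\begin{equation}\label{S2}
\sum_{s\in I_i}\E_JD_s^2=\sum_{t\in I_i}\Big(\E_JY_t^2+2\sum_{k=1}^{k_0}\E_J(Y_tY_{t+k})\Big)+\big(O(2^{-ck_0})+o(1)\big)\sum_{t\in I_i}\eta_t .
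\end{equation}

Fix $k\ge0$. The variable $X_{t+k}$ counts the points of $\cG^1_t(x)$ in $z(x)g_{-k}\Omega_{t+k}$. This set is tame at scale $O_k(\eta_t^{1/m})$, and is disjoint from $z(x)\Omega_t$ if $k\ge1$. Truncating $X_{t+k}$ at $T_t$ rather than at $T_{t+k}$ changes it by $o(\sqrt{\eta_t})$ in $L^2(J)$. We pass to the orbit of $J$ as in \S\ref{sec:T1} and apply Proposition \ref{cov}. Together with \eqref{key} and \eqref{key2}, it gives
\[
\E_JY_t^2=\mu_t+o(\eta_t),\qquad\E_J(Y_tY_{t+k})=o(\eta_t)\quad(k\ge1).
\]
Sum \eqref{S2} over $i$ and let $k_0\to\infty$. By \eqref{eta2} a single interval $I_i$ contributes $o(V_{s_i})$. Hence $\sum_{s\le N}\E_{s^-}D_s^2\sim\Psi(H_N)$ at $x$. With \eqref{S1} this proves \eqref{QV}.

\subsection{Completion of the proof}\label{step3}
We use the Skorokhod embedding for martingales \cite[Theorem A.1]{HH}. On a suitable filtered probability space, the process $\sum_{s\le N}D_s$ can be realised as $W(\sum_{s\le N}\vartheta_s)$, where $W$ is a standard Brownian motion and $\vartheta_s\ge0$. Moreover the variables $\vartheta_s-D_s^2$ are martingale differences, and $\E\vartheta_s^r\ll\E|D_s|^{2r}\ll\eta_s$.

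As $\sum\eta_sV_s^{-r}<\infty$, the series $\sum(\vartheta_s-D_s^2)/V_s$ converges almost surely. So \eqref{QV} gives $\sum_{s\le N}\vartheta_s\sim\sigma^2\Psi(H_N)$ almost surely. By the standard estimates for Brownian increments,
\[
\sum_{s\le N}D_s-W\big(\sigma^2\Psi(H_N)\big)
\]
is $o(\sqrt{V_N})$ in probability and $o(\sqrt{V_N\log\log V_N})$ almost surely. The sequence $\Psi(H_N)$ has bounded gaps. Thus (CLT) and (LIL) follow from \eqref{mart} and the corresponding properties of $W$. \hfill$\Box$

\section{The homogeneous theory: proofs of Theorems \ref{T3} and \ref{T4}}

\subsection{Proof of Theorem \ref{T3}}
Take $q=0$. Condition (T) holds by hypothesis. Here $\eta_t\asymp1$, and $\Omega_t=\Omega$ and $\mu_t=\mu$ do not depend on $t$. Everything in \S\ref{sec:T2} remains valid except the use of \eqref{seq} and Proposition \ref{cov}. So we only have to evaluate the right side of \eqref{S2}.

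Let $F(\Lambda)=\#(\Lambda\cap\Omega)-\mu$, so that $X_t(x)-\mu=F(g_th_0(x)\Z^m)$. Let $\nu_0$ be the invariant probability measure on the space of unimodular lattices. Shah and Yang \cite[Theorem 1.2]{SY} proved the following: if $\omega(A)<n$ and $\sH$ is not arithmetic, then for almost every $x$ the trajectory $\{g_th_0(x)\Z^m:t\ge0\}$ is equidistributed with respect to $\nu_0$. The same is then true for integer times. Indeed, any limit $\nu$ of the discrete averages is $g_1$-invariant and satisfies $\int_0^1g_s\nu\,ds=\nu_0$. So $\nu=\nu_0$, by the ergodicity of $g_1$.

Fix $k\ge0$ and $S\geq1$. Let $\phi(y)=\max\{-S,\min\{y,S\}\}$ and $Z_t=\phi(Y_t)\phi(Y_{t+k})$. The function $F$ is continuous $\nu_0$-almost everywhere. So, by \eqref{close}, almost surely
\[
\frac1N\sum_{t\le N}Z_t\longrightarrow\int\phi(F)\,\phi(F\circ g_k)\,d\nu_0 .
\]
Lemma \ref{series} applies to $(Z_t-\E_{t^-}Z_t)/t$, with $p=2$ and $w_t\ll t^{-2}(\log t)^{20}$. Hence the averages of $\E_{t^-}Z_t$ have the same limit. On good atoms $\E_{t^-}|Y_tY_{t+k}-Z_t|\ll S^{-c}$, because $p_0>2$. Let $S\to\infty$, and then let $k_0\to\infty$ in \eqref{S2}. Together with \eqref{S1}, this gives \eqref{QV} with
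\[
\sigma^2\mu=\sum_{k\in\Z}\int F\cdot(F\circ g_k)\,d\nu_0 .
\]

Since $m\ge3$, Rogers' formula \cite{Rogers} shows that $F\in L^2(\nu_0)$ and that the $k$th integral equals
\[
\sum_{\substack{i\ge1,\ j\ne0\\\gcd(i,j)=1}}\vol\big(i^{-1}\Omega\cap j^{-1}g_{-k}\Omega\big).
\]
The sets $g_{-k}\Omega$ partition $\{(v_0,v'):v'\ne0,\ |v_0|\|v'\|^n<c_0\}$. So for fixed $i,j$ the sum over $k$ is $\mu\max\{i,|j|\}^{-m}$. With $\varphi$ denoting Euler's function,
\[
\sigma^2=2\Big(1+2\sum_{i\ge2}\frac{\varphi(i)}{i^m}\Big)=\frac{4\zeta(n)}{\zeta(n+1)}-2 .
\]
The argument of \S\ref{step3} completes the proof. \hfill$\Box$

\subsection{Proof of Theorem \ref{T4}}
Let $\mathcal O$ be the ring of integers of $\mathbb F$. On the given line $P_a(x)=\alpha+\beta x$, and $a\mapsto(\alpha,\beta)$ identifies $\Z^m$ with $\mathcal O^2$. A non-zero algebraic integer has norm at least one in absolute value. So $\max\{|\alpha|,|\beta|\}\gg\|a\|^{1-e}$ for $a\ne0$, and $\omega(A)\le e-1$.

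Apply Theorem \ref{T1} to an approximating function equal to $(k\log k\log\log k)^{-1}$ for large $k$. For almost every $x$ we obtain infinitely many $a$ with
\[
|\alpha+\beta x|\ll\frac{1}{\|a\|^n\,l\log l},\qquad l=\log\|a\| .
\]
Put $G=\ep(l\log l)^{1/m}$. Let $\lambda\in\mathcal O\setminus\{0\}$ have coordinates at most $G$ in absolute value, and let $a'$ correspond to $(\lambda\alpha,\lambda\beta)$. Then
\[
G^{1-e}\|a\|\ll\|a'\|\ll G\|a\|,\qquad|P_{a'}(x)|\,\|a'\|^n\ll\frac{G^m}{l\log l}=\ep^m .
\]
Also $\|\ba'\|\asymp\|a'\|$, since $P_{a'}(x)$ is small. If $\ep$ is a small enough constant, each $a'$ is thus a solution for $\psi(k)=c_0/k$.

There are $\gg G^e\gg\sqrt{l\log l}$ such solutions. Their heights lie in an interval $(Q_1,Q_2]$ with $\Psi(Q_1)\asymp\Psi(Q_2)\asymp l$ and $\Psi(Q_2)-\Psi(Q_1)\ll\log l$. Hence $|N^0-\Psi|\gg\sqrt{l\log l}$ at $Q_1$ or at $Q_2$, which proves the theorem. \hfill$\Box$

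\end{document}
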